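# Regular sets of representatives for rational and omega-regular equivalence relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study equivalence relations accepted by finite automata with two independent one-way heads, the rational equivalence relations. We prove that each of them has a regular set of representatives, which can be computed from the automaton. This answers a question asked by Johnson in 1985. The proof extracts from transitivity a clock that every accepting run must respect.

It follows that a rational equivalence is the kernel of a rational function and has a rational complement, and that inclusion between rational equivalences is decidable. We also classify the $\omega$-regular equivalences on infinite words. Each is Borel reducible to eventual equality, and has an $\omega$-regular set of representatives exactly when it is smooth.

## 1. Introduction

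Rational relations are those accepted by finite automata with an independent one-way head on each tape [EM65]. A rational equivalence presents a quotient: words are names, and the automaton tells which names denote the same object. One would like to keep one name per object without leaving the regular languages. If the heads move in lockstep, the length-lexicographically least names will do. Eilenberg's cross-section theorem [Eil74] provides representatives for the kernel of a rational function.

Johnson [Joh85] asked whether *every* rational equivalence has a regular set of representatives, or equivalently whether it is the kernel of a rational function [Joh86]. He proved this in several cases, including deterministic relations and one-letter alphabets, and reduced the question to relations with finite classes. He also showed that neither the shortest nor the lexicographically least words need form a regular set. As far as we know, the general question has remained open. Theorem 2.3 answers it positively and effectively.

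One step of our proof resembles the method by which Kaiser, Rubin and Bárány [KRB08] found representatives for $\omega$-regular equivalences of countable index. They replace factors of words by factors of the same finite type, which an automaton cannot notice, and use transitivity to relate the resulting words. We apply a similar exchange to the two unread suffixes of an asynchronous run. Transitivity then shows that a certain numerical quantity, the *clock*, has nearly the same value under both heads. Two equivalent words can therefore be compared with bounded memory, provided that each letter is annotated with the type of the suffix following it.

We also return to infinite words and drop the assumption of countable index. Kuske and Lohrey [KL06] observed that eventual equality has no $\omega$-regular set of representatives, and Hjorth, Khoussainov, Montalbán and Nies [HKMN08] used it to build a structure without an injective presentation. We show that it is the only obstacle, and that every $\omega$-regular quotient can be described by equality and eventual equality (Theorems 2.6 and 2.7). This part uses the shuffling of [KRB08] together with a Baire category argument. It is independent of the part on finite words.

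## 2. Preliminaries

Alphabets are finite, positions start at $0$, and $w[i,j)$ is the factor of $w$ from position $i$ up to but excluding $j$. An *equivalence* is a symmetric and transitive relation $E$. We write $D$ for its domain and $[x]$ for the class of $x\in D$. A *set of representatives* is a subset of $D$ that meets every class exactly once. The *kernel* of a function $f$ is the relation $f(x)=f(y)$.

### 2.1. Rational relations

A *transducer* is a finite automaton whose transitions have labels $(a,\varepsilon)$ or $(\varepsilon,a)$ with $a\in\Sigma$. The label of a path is the componentwise product of the labels of its transitions. A relation is *rational* if it is the set of labels of the accepting runs of a transducer. A run labelled $(y,y')$ *passes through* $(i,j)$ if some initial part of it is labelled $(y[0,i),y'[0,j))$.

**Example 2.1.** The equivalence with classes $\{a^{2n}b^mc,\ a^nb^{2m}d\}$ is rational. The first word is shorter exactly when $n<m$, so the length-lexicographically least representatives do not form a regular set. The words ending in $c$ do. Here the choice uses information from the far end of the word.

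We use the following standard facts.

**Theorem 2.2** (Cf. [EM65], [Ber79], [BH77]).

1. Rational relations are effectively closed under union, inverse, composition, and restriction of either component to a regular language. Their domains are effectively regular. Products of regular languages and the relation $\neq$ are rational.
2. A rational function can be evaluated in linear time.
3. Equality of two rational functions is decidable.

Our main result is the following.

**Theorem 2.3.** *Every rational equivalence has a regular set of representatives. An automaton for such a set can be computed from a transducer for the equivalence.*

### 2.2. $\omega$-Regular relations

A relation on infinite words is *$\omega$-regular* if a Büchi automaton reading all components in lockstep accepts it. A family of sets $(L_z)_z$ is $\omega$-regular if the relation $y\in L_z$ is. We write $x\sim_e y$ if $x$ and $y$ differ in only finitely many positions. On $\{0,1\}^\omega$ this is the relation known as $E_0$.

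**Theorem 2.4** (Cf. [PP04], [Sie75]). *The $\omega$-regular relations are effectively the same as those definable in monadic second-order logic (MSO) over $(\mathbb N,<)$, and as those accepted by deterministic parity automata. Each of them effectively contains an $\omega$-regular function with the same domain.*

**Lemma 2.5** ([KL06, Lemma 2.4]). *If a family $(L_z)_z$ is accepted by a Büchi automaton with $n$ states, then every countable $L_z$ meets at most $n$ classes of $\sim_e$.*

An equivalence is *smooth* if it is the kernel of a Borel map into $\{0,1\}^\omega$. All $\omega$-regular relations and functions are Borel. Given finite words $u,v_0,v_1$ with $|v_0|=|v_1|$ and $\alpha\in\{0,1\}^\omega$, put
$$\chi_\alpha=u\,v_{\alpha[0]}\,v_{\alpha[1]}\cdots .$$
Such a triple *embeds $E_0$ in $E$* if, for all $\alpha,\beta$, we have $\chi_\alpha\mathrel E\chi_\beta$ exactly when $\alpha\sim_e\beta$.

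**Theorem 2.6.** *For every $\omega$-regular equivalence $E$ one can construct $\omega$-regular functions $f,g$ on $D$ such that*
$$x\mathrel E y\iff f(x)=f(y)\ \text{ and }\ g(x)\sim_e g(y).$$

**Theorem 2.7.** *For an $\omega$-regular equivalence $E$ the following conditions are equivalent, and it is decidable whether they hold.*

1. *$E$ has an $\omega$-regular set of representatives.*
2. *$E$ is smooth.*
3. *$E$ is the symmetric part of a Borel total preorder on $D$.*
4. *No triple of finite words embeds $E_0$ in $E$.*

## 3. Comparing equivalent finite words

Theorem 2.3 will follow from the next statement.

**Proposition 3.1.** *Let $E$ be a rational equivalence with finite classes. There is a linear order $\prec$ on $\Sigma^*$ such that*
$$\{(y,y')\in E : y'\prec y\}$$
*is rational. A transducer for this relation can be computed from one for $E$.*

*Proof.* We may assume that $E$ is nonempty. Fix a transducer for $E$ with $N$ states, each of which lies on an accepting run.

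No nonempty cycle reads from one tape only, since repeating it would produce an infinite class. Hence any $N$ consecutive transitions read from both tapes, and the label $(u,v)$ of every path satisfies
$$|u|\le N(|v|+1)\qquad\text{and}\qquad |v|\le N(|u|+1). \tag{1}$$

We proceed in three steps. The first attaches a clock value to every position of a word and shows that the clock advances at a definite rate. The second shows that runs almost preserve the clock. The third uses this to compare two words with bounded delay.

### 3.1. Clock step

The *type* $X(s)$ of a word $s$ is the set of states from which some path with first component $s$ leads to a final state. A state belongs to $X(us)$ exactly when some path with first component $u$ leads from it into $X(s)$. Thus
$$X(us)\text{ is determined by }u\text{ and }X(s). \tag{2}$$
These types are the states of the usual right-to-left subset automaton, as in the decomposition of rational functions in [EM65].

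For a word $p$ and a set of states $X$, let $\tau(p,X)$ be the least length of a word $v$ such that $(p,v)$ labels a path from an initial state into $X$. For $y\in D$ and $0\le i\le|y|$ define the *clock*
$$\tau_y(i)=\tau\big(y[0,i),\,X(y[i,|y|))\big).$$
This value exists, as one sees by cutting an accepting run on $(y,y)$. Finally, let $\mu(y)$ be the least length of a word in $[y]$.

**Lemma 3.2.** *Let $y\in D$.*

1. *If $y=ps$, then $\tau(p,X(s))\le\mu(y)\le\tau(p,X(s))+N(|s|+1)$.*
2. *If $i\le j\le |y|$, then $j-i\le N\big(\tau_y(j)-\tau_y(i)+1\big)$.*

*Proof.* *Item 1.* Take an accepting run on $(y,z)$ with $|z|=\mu(y)$, and cut it at a point where exactly $p$ has been read from the first tape. The state there lies in $X(s)$. This gives the first inequality.

For the second, take a path witnessing $\tau(p,X(s))$. Prolong it to a final state by a path with first component $s$. By (1), this adds at most $N(|s|+1)$ letters on the second tape. The whole second component is a word of $[y]$.

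*Item 2.* Take a path witnessing $\tau_y(j)$, and cut it at a point where exactly $y[0,i)$ has been read from the first tape. The state there lies in $X(y[i,|y|))$. So the part before the cut reads at least $\tau_y(i)$ letters from the second tape. The rest of the path is labelled $(y[i,j),v)$ with $|v|\le\tau_y(j)-\tau_y(i)$. Now apply (1). ∎

### 3.2. Exchange step

Lemma 3.2(1) ties the clock to the class invariant $\mu$, but only near the end of a word. By exchanging the unread suffixes we can bring any point of a run near the end.

**Lemma 3.3.** *Put $c=N^24^N$. If an accepting run on $(y,y')$ passes through $(i,j)$, then*
$$|\tau_y(i)-\tau_{y'}(j)|\le c .$$

*Proof.* Write $y=ps$ and $y'=p's'$ with $|p|=i$ and $|p'|=j$. Let $q$ be the state of the run after reading $(p,p')$.

Consider the paths from $q$ to a final state whose label $(t,t')$ satisfies
$$X(t)=X(s)\qquad\text{and}\qquad X(t')=X(s').$$
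The remainder of the given run is such a path. Choose a shortest one, and let $(t,t')$ be its label.

To each point of this path attach the current state and the types of the two words still to be read. Suppose that two points carried the same triple. Then we could delete the part between them, and by (2) this would change neither $X(t)$ nor $X(t')$. So the path has at most $N4^N$ points, and both $|t|+1$ and $|t'|+1$ are at most $N4^N$.

The pair $(pt,p't')$ is accepted. By symmetry and transitivity, $pt$ and $p't'$ have the same class, so $\mu(pt)=\mu(p't')$. Call this number $\mu$. Lemma 3.2(1), applied to $pt$ and to $p't'$, puts both
$$\tau_y(i)=\tau(p,X(t))\qquad\text{and}\qquad\tau_{y'}(j)=\tau(p',X(t'))$$
in the interval $[\mu-c,\mu]$. ∎

### 3.3. Comparison step

For a word $y$ of length $n$ put $X_i=X(y[i,n))$, and define its *annotation*
$$\widehat y=X_0\;(y[0],X_1)\;(y[1],X_2)\cdots(y[n-1],X_n).$$
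Fix a linear order on the finite set of symbols used here. Let $y'\prec y$ if $\widehat{y'}$ is lexicographically smaller than $\widehat y$, a proper prefix counting as smaller. Since $\widehat y$ determines $y$, this is a linear order.

For $y\in D$, the first $m+1$ symbols of $\widehat y$ determine $\tau_y(m)$. This is the purpose of the annotation.

**Lemma 3.4.** *Put $k=N(c+1)$. Suppose that an accepting run on $(y,y')$ passes through $(i,j)$, and that $\widehat y$ and $\widehat{y'}$ agree in their first $\min(i,j)+1$ symbols. Then $|i-j|\le k$.*

*Proof.* Suppose that $i\le j$. Then $\tau_{y'}(i)=\tau_y(i)$. Lemma 3.2(2) for $y'$ and Lemma 3.3 give
$$j-i\le N\big(\tau_{y'}(j)-\tau_{y'}(i)+1\big)=N\big(\tau_{y'}(j)-\tau_y(i)+1\big)\le N(c+1).$$
If $j\le i$, interchange the roles of $y$ and $y'$. ∎

We now describe a transducer for the relation in the proposition. The queue in it is the usual device for handling bounded delay [FS93].

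- It simulates the transducer for $E$.
- On each tape it guesses the annotation. It checks each $X_i$ against the next letter and $X_{i+1}$ using (2), and checks at the end that $X_n=X(\varepsilon)$. Only the true annotation passes these checks.
- It compares the two annotations from left to right. The two initial symbols are compared at the start. After that, the symbols read by the leading head and not yet matched by the other head are kept in a queue of capacity $k$. If the queue overflows, the computation blocks.
- At the first mismatch it records which annotation is smaller and discards the queue. If the input ends without a mismatch, the queue shows whether one annotation is a proper prefix of the other.
- It accepts if the simulated run accepts and the comparison gives $y'\prec y$.

Every accepted pair belongs to $E$ and satisfies $y'\prec y$. Conversely, take such a pair, any accepting run on it, and the correct guesses. Until a mismatch is found, the queue at the point $(i,j)$ holds $|i-j|$ symbols. By Lemma 3.4 it never overflows, so the pair is accepted.

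All these constructions are effective, and Proposition 3.1 is proved. ∎

## 4. Invariants of $\omega$-regular equivalences

Fix an $\omega$-regular equivalence $E$. We first replace its classes by countable sets.

**Proposition 4.1.** *One can construct an $\omega$-regular family $(Y_x)_{x\in D}$ of nonempty countable sets such that $Y_x=Y_{x'}$ if $x\mathrel E x'$, and $Y_x\cap Y_{x'}=\emptyset$ otherwise.*

The members of $Y_x$ will be codes of closed sets in which $[x]$ is comeagre. The codes are given by the Myhill–Nerode construction, applied level by level.

For $L\subseteq\Sigma^\omega$ write $u^{-1}L=\{w: uw\in L\}$. For each $m$, number the sets $u^{-1}L$ with $|u|=m$ as $1,2,\dots$, in the order of the lexicographically least words $u$ that produce them. Let $\nu_L(u)$ be the number of $u^{-1}L$. The *skeleton* $\mathrm{sk}(L)$ is the infinite word whose $m$th letter records

- the map $(\nu_L(u),a)\mapsto\nu_L(ua)$ for $|u|=m$, and
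- the number, if any, given to the empty set at level $m$.

The skeleton determines $\nu_L$ and the set of finite prefixes of $L$. In particular, distinct closed sets have distinct skeletons.

If $(L_z)_z$ is accepted by a deterministic automaton with $W$ states, then $\nu_{L_z}\le W$, so the skeletons use a fixed finite alphabet. Equality of $u^{-1}L_z$ and $v^{-1}L_z$ for $|u|=|v|$ is expressible in MSO. Hence so is $\nu_{L_z}(u)=i$ for each $i\le W$, and the map $z\mapsto\mathrm{sk}(L_z)$ is $\omega$-regular.

### 4.1. Detour step

For a nonempty closed set $K$, let $\mathrm{Res}_m(K)$ be the finite family of nonempty sets $u^{-1}K$ with $|u|=m$. It determines $\mathrm{Res}_{m+1}(K)$. We use three notions.

- $K\equiv K'$ if $\mathrm{Res}_m(K)=\mathrm{Res}_m(K')$ for almost all $m$.
- $K\sqsubseteq K'$ if, for almost all $m$, every member of $\mathrm{Res}_m(K)$ is contained in a member of $\mathrm{Res}_m(K')$. This is a preorder.
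- $K$ is *recurrent* if $K\cap v\Sigma^\omega\equiv K$ whenever this intersection is nonempty.

Comparing components by inclusion of their residuals is a familiar idea from the minimisation of co-Büchi automata [AK19].

Take a deterministic parity automaton for $E$, with state set $Q$ and transition function $\delta$. It accepts when the largest priority seen infinitely often is even.

Let $x\mathrel E y$, let $\rho$ be the run on $(x,y)$, and let $p$ be its largest recurring priority. Form the graph whose vertices are the pairs $(m,q)$ with $q$ of priority at most $p$. It has an edge labelled $a$ from $(m,q)$ to $(m+1,\delta(q,(x[m],a)))$ whenever both are vertices. Let $B$ be the set of vertices from which $(m,\rho[m])$ is reachable for almost all $m$. Thus $B$ contains the vertices of all detours that eventually return to $\rho$.

Let $n$ be such that $\rho$ has no priority above $p$ from position $n$ on. Define
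$$K(x,y,n)=\{\,y[0,n)\,z:\ z\text{ labels an infinite path in }B\text{ from }(n,\rho[n])\,\}.$$
This set is closed and contains $y$. If it is recurrent, we call it an *$x$-piece*.

**Lemma 4.2.** *Let $x\in D$.*

1. *The class $[x]$ is comeagre in every $x$-piece.*
2. *There are countably many $x$-pieces, and they fall into finitely many $\equiv$-classes.*
3. *Every $y\in[x]$ lies in an $x$-piece.*

*Proof.* *Item 1.* For $w\in K(x,y,n)$, the run on $(x,w)$ has no priority above $p$ from $n$ on. For each $m$, the words whose run sees $p$ after position $m$ form a relatively open set. This set is dense, because every finite path in $B$ can be prolonged to join $\rho$ and follow it. The intersection of these sets is contained in $[x]$.

*Item 2.* Fix $p$. A vertex lies in $B$ exactly when one of its successors does. So two sets $B$ that differ at one level differ at all later levels, and at most $2^{|Q|}$ sets $B$ occur. The set $K(x,y,n)$ is determined by $p$, $B$ and $y[0,n)$, which proves countability.

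Now fix $B$ as well. For $m\ge n$, let $F^n_m$ be the set of states $q$ such that $(m,q)$ is reachable in $B$ from $(n,\rho[n])$. This set determines both $F^n_{m+1}$ and $\mathrm{Res}_m(K(x,y,n))$. Two sequences of this kind that agree at one level therefore agree from then on. Up to eventual equality there are at most $2^{|Q|}$ of them, so there are finitely many $\equiv$-classes.

*Item 3.* Fix $y$. We have $F^{n'}_m\subseteq F^n_m$ whenever $n\le n'\le m$. Since there are only finitely many sequences up to eventual equality, we can choose $n$ so that $F^{n'}$ is eventually equal to $F^n$ for every $n'\ge n$.

Let $v$ be a prefix of a word in $K=K(x,y,n)$. If $|v|\le n$, then $K\cap v\Sigma^\omega=K$. Otherwise $v$ leads to a vertex of $B$, from which some $(n',\rho[n'])$ is reachable. For $m\ge n'$, the set of states reachable at level $m$ from that vertex lies between $F^{n'}_m$ and $F^n_m$. These two sets are equal for almost all $m$. Hence $K$ is recurrent. ∎

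### 4.2. Category step

A *piece* of a class $C$ is an $x$-piece for some $x\in C$. A piece $K$ is *maximal* if $K\sqsubseteq K'$ implies $K'\sqsubseteq K$ for every piece $K'$ of $C$.

**Lemma 4.3.** *Every class has at least one and at most countably many maximal pieces. Distinct classes have no piece in common.*

*Proof.* Fix $x\in C$, and let $K$ be any piece of $C$. The set $C\cap K$ is comeagre in $K$ and is covered by countably many $x$-pieces, which are closed. By Baire's theorem, some $x$-piece $K'$ contains a nonempty set $K\cap v\Sigma^\omega$. Since $K$ is recurrent, $K\sqsubseteq K'$.

Thus every piece lies below an $x$-piece. By Lemma 4.2(2), some $x$-piece is maximal among the $x$-pieces, and it is then maximal among all pieces.

Let $K$ be maximal. Then $K\sqsubseteq K'\sqsubseteq K$ for some $x$-piece $K'$. For large $m$, the finite families $\mathrm{Res}_m(K)$ and $\mathrm{Res}_m(K')$ therefore have the same inclusion-maximal members. Take a common member $T=u^{-1}K=u'^{-1}K'$. Recurrence gives
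$$K\equiv uT\equiv u'T\equiv K'.$$
So, for some level $l$, the set $K$ is specified by a map from $\Sigma^l$ to the finite family $\mathrm{Res}_l(K')\cup\{\emptyset\}$. There are countably many choices of $K'$, $l$ and this map.

Finally, two disjoint sets cannot both be comeagre in one nonempty compact space. ∎

The sets $K(x,y,n)$ form an $\omega$-regular family. Recurrence, $\sqsubseteq$ and maximality are expressible in MSO, since they involve only quantification over words and positions and splicing of words at a common position. Hence
$$Y_x=\{\mathrm{sk}(K):K\text{ is a maximal piece of }[x]\}$$
is an $\omega$-regular family. By Lemma 4.3 it has the properties claimed in Proposition 4.1. ∎

### 4.3. Coding step

We now prove Theorem 2.6. Put $f(x)=\mathrm{sk}(Y_x)$. For $y\in Y_x$ define $\widetilde y$ by
$$\widetilde y[m]=\big(y[m],\ \nu_{Y_x}(y[0,m))\big),$$
and let $Z_x=\{\widetilde y:y\in Y_x\}$. These sets form an $\omega$-regular family, are countable, and depend only on $[x]$.

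By Lemma 2.5, each $Z_x$ meets a bounded number of $\sim_e$-classes. By Theorem 2.4 we can choose, as an $\omega$-regular function of $x$, a list $z_1,\dots,z_r$ of members of $Z_x$, one from each of these classes.

At each level $m$ the suffixes $z_i[m,\infty)$ are distinct. Rank them lexicographically. Let $g(x)[m]$ record, for each rank, the first letter of the suffix of that rank and the rank of the same word at level $m+1$. The function $g$ is $\omega$-regular. Moreover, $g(x)[m,\infty)$ and the set $\{z_i[m,\infty):i\le r\}$ determine each other. Therefore $g(x)\sim_e g(x')$ exactly when $Z_x$ and $Z_{x'}$ meet the same $\sim_e$-classes.

If $x\mathrel E x'$, it follows that $f(x)=f(x')$ and $g(x)\sim_e g(x')$.

Conversely, assume these two conditions. Then $\nu_{Y_x}=\nu_{Y_{x'}}$, and there are $y\in Y_x$ and $y'\in Y_{x'}$ with $\widetilde y\sim_e\widetilde{y'}$. For large $m$ we have
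$$y[m,\infty)=y'[m,\infty)\qquad\text{and}\qquad y[0,m)^{-1}Y_x=y'[0,m)^{-1}Y_x.$$
Thus $y'\in Y_x\cap Y_{x'}$, and $x\mathrel E x'$. ∎

### 4.4. Shuffling step

Let $\mathcal B$ be a Büchi automaton, with state set $P$, for the set of triples $(x,f(x),g(x))$. A *fork* is a reachable accepting state $q$ together with two cycles at $q$, labelled $(v_0,a,b_0)$ and $(v_1,a,b_1)$, where $b_0\ne b_1$. The common middle component forces the cycles to have equal length.

**Lemma 4.4.** *If $\mathcal B$ has a fork, then a triple of finite words embeds $E_0$ in $E$. Otherwise $E$ has an $\omega$-regular set of representatives.*

*Proof.* Given a fork, let $(u,a',b')$ label a path from an initial state to $q$. Shuffling the two cycles according to $\alpha$ gives an accepting run. Hence
$$f(\chi_\alpha)=a'a^\omega\qquad\text{and}\qquad g(\chi_\alpha)=b'\,b_{\alpha[0]}b_{\alpha[1]}\cdots .$$
By Theorem 2.6, the triple $(u,v_0,v_1)$ embeds $E_0$.

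Now suppose that there is no fork. For a class $C$, let $G_n(C)$ consist of the words $g(x)$, $x\in C$, such that some run on $(x,f(x),g(x))$ is at position $n$ in an accepting state that it visits infinitely often. Some $G_n(C)$ is nonempty. We claim that each is finite.

Otherwise, choose $|P|+1$ distinct members with the same prefix of length $n$, and with witnessing runs in the same state $q$ at position $n$. These members are pairwise $\sim_e$, so they all agree from some position $m>n$ on. Two of the runs, say $r$ and $r'$, are in the same state at $m$. Let $m'>m$ be a position where $r$ visits $q$.

One cycle at $q$ follows $r$ from $n$ to $m'$. Another follows $r'$ from $n$ to $m$, and then $r$ to $m'$. Their middle components agree, because $f$ is constant on $C$. Their third components differ in $[n,m)$. This is a fork, a contradiction.

Let $h(x)$ be the pair consisting of $f(x)$ and the lexicographically least word of the first nonempty set $G_n([x])$. The function $h$ is MSO-definable and depends only on $[x]$. Its second component is $\sim_e g(x)$, so its kernel is $E$. By Theorem 2.4, $h$ has an $\omega$-regular right inverse on its range. The range of that inverse is an $\omega$-regular set of representatives. ∎

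## 5. Consequences

**Theorem 2.3.** *Every rational equivalence has a regular set of representatives, and an automaton for such a set can be computed.*

*Proof.* We first reduce to finite classes. This reduction is due to Johnson [Joh85], and we include an argument for completeness.

Take a transducer for $E$ with $N$ states. Let $D'$ be the set of words $y\in D$ such that no accepting run with second component $y$ contains a nonempty cycle reading only from the second tape. A transducer can guess such a cycle, so $D'$ is effectively regular.

Deleting such a cycle from a run on $(x,y)$ gives a shorter word in $[x]=[y]$. Hence the shortest words of every class lie in $D'$. On the other hand, if $x\mathrel E y$ and $y\in D'$, then a run on $(x,y)$ has fewer than $N$ consecutive transitions on the second tape. This gives $|y|\le N(|x|+1)$.

Thus $E'=E\cap(D'\times D')$ is a rational equivalence with finite classes, and every class of $E$ contains exactly one class of $E'$. Apply Proposition 3.1 to $E'$, and put
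$$S=D'\setminus\{\,y:\ y\mathrel{E'}y'\text{ for some }y'\prec y\,\}.$$
By Theorem 2.2, $S$ is effectively regular. It consists of the $\prec$-least word of each class of $E'$, so it is a set of representatives of $E$. ∎

**Corollary 5.1.** *Let $E$ be a rational equivalence.*

1. *$E$ is the kernel of a rational function that sends each word of $D$ to an equivalent word.*
2. *Membership in $E$ can be tested in linear time.*
3. *The complement of $E$ is rational.*

*Given transducers that are promised to accept equivalences, one can compute their numbers of classes and decide inclusion and equality between them.*

*Proof.* The relation $E\cap(D\times S)$ is a rational function $\sigma$ as in item 1. Item 2 follows from Theorem 2.2(2). The complement of $E$ consists of the pairs with a component outside $D$ and the pairs with $\sigma(x)\ne\sigma(y)$. The latter form a composition of $\sigma$, $\ne$ and $\sigma^{-1}$, which proves item 3.

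The number of classes is $|S|$. If $E_1,E_2$ have domains $D_1,D_2$ and functions $\sigma_1,\sigma_2$, then $E_1\subseteq E_2$ exactly when $D_1\subseteq D_2$ and $\sigma_2\circ\sigma_1=\sigma_2$ on $D_1$. This is decidable by Theorem 2.2(3). ∎

Following Sakarovitch [Sak87], call a finitely generated monoid *rational* if a rational function sends each word over the generators to a canonical word with the same value.

**Corollary 5.2.** *A finitely generated monoid is rational if and only if its word problem is a rational relation.*

*Proof.* The kernel of a rational function is rational. The converse is Corollary 5.1(1). ∎

In the same way, a structure presented by rational relations modulo a rational congruence has such a presentation with unique names. It suffices to restrict every tape to $S$.

### 5.1. Infinite words

*Proof of Theorem 2.7.* For $1\Rightarrow2$, the map sending a word to its representative is $\omega$-regular, hence Borel. For $2\Rightarrow3$, pull back the lexicographic order.

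For $3\Rightarrow4$, suppose that a triple embeds $E_0$, and let $<$ be the strict part of the preorder. The Borel set $A=\{(\alpha,\beta):\chi_\alpha<\chi_\beta\}$ is invariant under finite changes. By the topological zero–one law [Kec95, 8.47], it is meagre or comeagre. Its mirror image has the same category. But the two sets are disjoint and cover the complement of the meagre set $E_0$, which is impossible.

Lemma 4.4 gives $4\Rightarrow1$. It also shows that the conditions hold exactly when $\mathcal B$ has no fork. This is a reachability question in the product of $\mathcal B$ with itself. ∎

Theorem 2.7 is an effective form, for automata, of the Glimm–Effros dichotomy of Harrington, Kechris and Louveau [HKL90]. Their dichotomy gives a lower bound for non-smooth Borel equivalences. In the $\omega$-regular case that bound is also an upper bound.

**Corollary 5.3.** *Every $\omega$-regular equivalence is Borel bireducible with equality on a finite set, equality on $\mathbb N$, equality on $\{0,1\}^\omega$, or $E_0$.*

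*Proof.* Send $x$ to the concatenation of the blocks $f(x)[0,m)\,g(x)[m]$ for $m=0,1,\dots$, writing letters in a binary code of fixed length. By Theorem 2.6, this is a Borel reduction to $E_0$.

If $E$ is not smooth, Theorem 2.7 gives a reduction in the other direction. If it is smooth, it is bireducible with equality on a Borel set of representatives. Such a set is countable or Borel isomorphic to $\{0,1\}^\omega$. ∎

Recall that an $\omega$-automatic presentation gives the names, the equality and the relations of a structure by $\omega$-regular relations. It is *injective* if names are unique.

**Corollary 5.4.** *A structure has an injective $\omega$-automatic presentation if and only if some expansion of it by a linear order is $\omega$-automatic. In particular, every $\omega$-automatic linear order has an injective presentation.*

*Proof.* An injective presentation can be expanded by the lexicographic order. Conversely, a presented linear order gives condition 3 of Theorem 2.7 for the equality of the presentation. We can then restrict the presentation to an $\omega$-regular set of representatives. ∎

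### 5.2. Failure for two-way transducers

Theorem 2.3 needs one-way heads. A nondeterministic two-way transducer can relate each word to itself and to its reversal. Suppose that this equivalence had a regular set of representatives $S$. Choose $n,p\ge1$ such that $a^n$ and $a^{n+p}$ have the same image in the syntactic monoid of $S$. The palindrome $a^nba^n$ lies in $S$. Hence so do $a^{n+p}ba^n$ and $a^nba^{n+p}$, which are distinct and equivalent.

**Future work.** We have not tried to minimise the automaton constructed in Theorem 2.3. We also do not know whether every equivalence of countable index accepted by an asynchronous Büchi transducer has an $\omega$-regular set of representatives.
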